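\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=32mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Spec}{\operatorname{Spec}}

\subjclass[2020]{Primary 42C10; Secondary 42A24, 46E30}
\keywords{Walsh--Paley system, de la Vall\'ee Poussin means, everywhere
divergence, Orlicz classes, Riesz products}

\begin{document}
\title[Divergence beyond the square-root scale]{de la Vall\'ee Poussin Means
of Walsh--Fourier Series: Divergence beyond the Square-Root Scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

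\begin{abstract}
We consider de la Vall\'ee Poussin means of Walsh--Fourier series with
nondecreasing windows $\lambda_n$. If $n/\lambda_n$ is unbounded and
$\omega(t)=o(t(\log t)^{3/4})$, we construct a nonnegative function in the
Orlicz class $L_\omega$ whose means are unbounded at every point. The
exponent previously known was $1/2$, both for these means (Goginava) and for
partial sums (Bochkarev). In particular, $L\sqrt{\log L}$ does not guarantee
almost everywhere convergence, which answers a question of Goginava. We also
bound the possible growth of the means from above and below in terms of
$n/\lambda_n$.
\end{abstract}

\maketitle

\section{Introduction}

How much integrability forces a Fourier series to converge almost everywhere
has been a basic question since Kolmogorov's examples of divergence in $L^1$.
For the trigonometric system, Antonov \cite{Antonov} proved convergence in
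$L\log L\log\log\log L$, and a recent preprint \cite{OpenAI} announces
convergence in $L\log L$. Konyagin \cite{Konyagin} obtained everywhere
divergence in Orlicz classes with growth $o(t\sqrt{\log t/\log\log t})$, and
Gabdullin \cite{Gabdullin} has recently reached $o(t\sqrt{\log t})$. The
partial sums of an integrable function are $o(\log n)$ almost everywhere by a
theorem of Hardy \cite{Hardy}. Konyagin \cite[Conjecture 2.3]{Konyagin-ICM}
conjectured that they are $o(\sqrt{\log n})$.

For the Walsh--Paley system, convergence in $L\log L\log\log\log L$ is due to
Sj\"olin and Soria \cite{Sjolin-Soria}. Bochkarev \cite{Bochkarev}, improving
results of Schipp and Moon, constructed everywhere divergent series in all
Orlicz classes with growth $o(t\sqrt{\log t})$. To our knowledge this bound
has not been improved; see the recent survey \cite{Episkoposian}. The
standard facts of dyadic analysis used below can be found in \cite{SWS}.

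Throughout, $\lambda=\{\lambda_n\}_{n\ge1}$ is a sequence of integers with
\begin{equation}\label{eq:lambda}
1\le\lambda_n\le n,\qquad \lambda_n\le\lambda_{n+1}\qquad(n\in\mathbb N).
\end{equation}
If $S_k(f)$ are the Walsh partial sums of $f\in L^1([0,1))$, the
corresponding de la Vall\'ee Poussin means are
\[
V_n^{(\lambda)}(f;x):=\frac1{\lambda_n+1}\sum_{k=n-\lambda_n}^nS_k(f;x).
\]
By an Orlicz function we mean a continuous convex function
$\omega:[0,\infty)\to[0,\infty)$ that vanishes exactly at $0$. Then
$\omega(t)/t$ is nondecreasing. The class $L_\omega([0,1))$ consists of the
measurable $f$ with $\int_0^1\omega(|f|)<\infty$, and it is contained in
$L^1([0,1))$.

In the trigonometric case, the condition $n=O(\lambda_n)$ is sufficient
(Leindler \cite{Leindler}) and necessary (Tandori \cite{Tandori}) for the
means of every integrable function to converge almost everywhere. Walsh
analogues were obtained by Goginava and Mukhamedov \cite{GM} and by Goginava
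\cite{Goginava}. The latter paper shows that if $n/\lambda_n$ is unbounded,
then everywhere divergence occurs in $L_\omega$ whenever
$\omega(t)=o(t\sqrt{\log t})$. It ends by asking whether $L\sqrt{\log L}$ is
a class of almost everywhere convergence.

Our main result raises the exponent from $1/2$ to $3/4$ and also measures the
speed of divergence.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:lambda}.
\begin{itemize}
\item[(a)] For every $f\in L^1([0,1))$ and almost every $x$,
\[
V_n^{(\lambda)}(f;x)-f(x)=o\Bigl(\log\frac{2n}{\lambda_n}\Bigr)
\qquad(n\to\infty).
\]
\item[(b)] Let $\omega$ be an Orlicz function and let
$\psi:[1,\infty)\to[1,\infty)$ be nondecreasing, with
\begin{equation}\label{eq:growth}
\omega(t)\psi(t)=o\bigl(t(\log t)^{3/4}\bigr)\qquad(t\to\infty).
\end{equation}
If
\begin{equation}\label{eq:bad}
\sup_{n\ge1}\frac n{\lambda_n}=\infty,
\end{equation}
then some nonnegative $f\in L_\omega([0,1))$ satisfies
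\[
\limsup_{n\to\infty}\frac{|V_n^{(\lambda)}(f;x)|}{\psi(n/\lambda_n)}=\infty
\qquad\text{for every }x\in[0,1).
\]
\end{itemize}
\end{theorem}

Taking $\psi\equiv1$ and $\omega(t)=t\log^\beta(e+t)$, we obtain everywhere
divergence in $L(\log L)^\beta$ for all $0\le\beta<3/4$. Thus the question in
\cite{Goginava} has a negative answer for every window sequence satisfying
\eqref{eq:bad}.

If $\lambda_n\equiv1$, then $|V_n^{(\lambda)}(f;x)-S_n(f;x)|\le\|f\|_1$.
Part (b) therefore gives the following improvement of Bochkarev's theorem.

\begin{corollary}\label{cor:partial}
For $\omega$ and $\psi$ as in Theorem~\ref{thm:main}(b), there is a
nonnegative $f\in L_\omega([0,1))$ such that
\[
\limsup_{n\to\infty}\frac{|S_n(f;x)|}{\psi(n)}=\infty
\qquad\text{for every }x\in[0,1).
\]
\end{corollary}

With $\omega(t)=t$, any nondecreasing $\psi(t)=o((\log t)^{3/4})$ is allowed.
Hence the Walsh counterpart of Konyagin's conjecture is false.

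\begin{remark}
The main contribution is part (b). Part (a) follows from classical kernel
estimates. It contains \cite[Theorem 1.1(a)]{Goginava}, which is the case
$n=O(\lambda_n)$, and it shows that the exponent in \eqref{eq:growth} cannot
exceed $1$. We do not know whether $3/4$ is optimal.

The proof of (b) builds on two earlier devices. The first is to repeat a
block of binary digits of the index and use these digits to select terms of
one sign. We take it from \cite{GM,Goginava}, whose polynomials are in the
tradition of those of Schipp and Bochkarev. The second is to let a term act
only if a short string of digits agrees with the corresponding string of the
point $x$, so that $s$ such terms cost about $s^2$ digits. This appears in
Gabdullin's trigonometric construction \cite{Gabdullin}. Each device alone
leads to the exponent $1/2$. Here each of the $s$ agreements switches on a
bounded martingale with $s$ steps and variation of order $\sqrt s$. The
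digits that select its increments are shared by all the possible strings.
We therefore get partial sums of order $s^{3/2}$ from only $O(s^2)$ digits.
\end{remark}

\section{Preliminaries and a nonnegative block polynomial}

Write $n=\sum_{j\ge0}n_j2^j$, with $n_j\in\{0,1\}$, for the binary expansion
of an integer $n\ge0$. Let $\oplus$ denote digitwise addition modulo $2$, and
put $|n|:=\lfloor\log_2n\rfloor$ for $n\ge1$. The Rademacher and Walsh--Paley
functions are
\[
r_j(x):=(-1)^{\lfloor2^{j+1}x\rfloor},\qquad w_n:=\prod_{j\ge0}r_j^{n_j},
\]
so that $w_nw_m=w_{n\oplus m}$. We set
\[
\widehat f(k):=\int_0^1fw_k,\qquad S_n(f):=\sum_{0\le k<n}\widehat f(k)w_k,
\qquad\Spec(f):=\{k:\widehat f(k)\ne0\}.
\]
The Walsh polynomials with spectrum in $[0,2^\gamma)$ are exactly the
functions of the independent signs $r_0,\dots,r_{\gamma-1}$. Put
\[
E_jF:=S_{2^j}(F),\qquad \Delta_jF:=E_{j+1}F-E_jF.
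\]
For a Walsh polynomial $F$ and any $x$, the value $E_jF(x)$ is obtained by
keeping $r_0(x),\dots,r_{j-1}(x)$ fixed and averaging over all other signs.

We have $k<v$ exactly when $k\ne v$ and $v_j=1$ at the highest position $j$
where $k$ and $v$ differ. Thus
\begin{equation}\label{eq:digits}
\{k\oplus v:0\le k<v\}=\bigcup_{j:\,v_j=1}[2^j,2^{j+1})\cap\mathbb Z .
\end{equation}
Since $\widehat{w_vF}(k)=\widehat F(k\oplus v)$, this gives Paley's classical
identity
\begin{equation}\label{eq:Paley}
S_v(w_vF)=w_v\sum_{j\ge0}v_j\Delta_jF.
\end{equation}

We first construct a small family of bounded functions such that, at each
point, some product of its members has large martingale variation.

\begin{lemma}\label{lem:products}
Let $s=2^h$ with $h\in\mathbb N$, and put $\gamma:=s(h+s+1)$ and $M:=4s^2$.
There are Walsh polynomials $\varphi_0,\dots,\varphi_{M-1}$, with values in
$[-1,1]$ and spectra in $[0,2^\gamma)$, having the following property. For
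every $x\in[0,1)$ there is a set $A\subset\{0,\dots,M-1\}$ such that
$\Phi_A:=\prod_{\nu\in A}\varphi_\nu$ satisfies
\begin{equation}\label{eq:variation}
\sum_{j=0}^{\gamma-1}|\Delta_j\Phi_A(x)|\ge\frac{s^{3/2}}{24}.
\end{equation}
\end{lemma}

\begin{proof}
Divide $r_0,\dots,r_{\gamma-1}$ into $s$ consecutive groups of length
$h+s+1$. For $0\le q<s$ put $j_q:=q(h+s+1)+h$. The $q$th group consists, in
this order, of the \emph{address}
\[
\alpha_q:=(r_{j_q-h},\dots,r_{j_q-1})\in\{\pm1\}^h,
\]
the $s$ middle signs $r_{j_q},\dots,r_{j_q+s-1}$, and the last sign
$r_{j_q+s}$.

From the middle signs we form the classical complex Riesz products
\[
Z_{q,k}:=\prod_{l=0}^{k-1}\Bigl(1+\frac{\mathrm i\,r_{j_q+l}}{\sqrt s}\Bigr),
\qquad 0\le k\le s.
\]
At every point $|Z_{q,k}|=(1+1/s)^{k/2}$. Therefore
\begin{equation}\label{eq:Z}
|Z_{q,s}|\le2,\qquad
|Z_{q,k+1}-Z_{q,k}|=\frac{|Z_{q,k}|}{\sqrt s}\ge\frac1{\sqrt s}
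\quad(0\le k<s).
\end{equation}
Let $Z^{(0)}_{q,k}$ and $Z^{(1)}_{q,k}$ be the real and imaginary parts of
$Z_{q,k}$. For
\[
0\le q<s,\qquad u\in\{\pm1\}^h,\qquad\tau\in\{\pm1\},\qquad
\varepsilon\in\{0,1\},
\]
define
\begin{equation}\label{eq:phi}
\varphi_{q,u,\tau,\varepsilon}
:=1-\mathbf 1_{\{\alpha_q=u\}}\,\mathbf 1_{\{r_{j_q+s}=\tau\}}
\Bigl(1+\frac12Z^{(\varepsilon)}_{q,s}\Bigr).
\end{equation}
These $4s^2$ functions, listed in any order, are the $\varphi_\nu$. The
function \eqref{eq:phi} depends only on the $q$th group. By \eqref{eq:Z} the
last bracket lies in $[0,2]$, and the product of the two indicators has
integral $1/(2s)$. Hence
\begin{equation}\label{eq:mean}
-1\le\varphi_{q,u,\tau,\varepsilon}\le1,\qquad
\int_0^1\varphi_{q,u,\tau,\varepsilon}\ge1-\frac1s.
\end{equation}

Now fix $x$. For each $q$ put
\[
u_q:=\alpha_q(x),\qquad \tau_q:=-r_{j_q+s}(x).
\]
By \eqref{eq:Z} and the inequality
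$|z|\le|\operatorname{Re}z|+|\operatorname{Im}z|$, we can choose
$\varepsilon_q\in\{0,1\}$ with
\begin{equation}\label{eq:eps}
\sum_{k=0}^{s-1}
\bigl|Z^{(\varepsilon_q)}_{q,k+1}(x)-Z^{(\varepsilon_q)}_{q,k}(x)\bigr|
\ge\frac{\sqrt s}2.
\end{equation}
With these parameters frozen, let
$F_q:=\varphi_{q,u_q,\tau_q,\varepsilon_q}$, and let $A$ be the set of
indices of these $s$ functions. Thus $\Phi_A=F_0\cdots F_{s-1}$. The choice
of $\tau_q$ ensures that
\begin{equation}\label{eq:one}
F_q(x)=1\qquad(0\le q<s).
\end{equation}

Let $0\le q<s$ and $0\le k\le s$. The operator $E_{j_q+k}$ keeps the groups
before the $q$th fixed and averages over the groups after it. By independence
and \eqref{eq:one},
\[
E_{j_q+k}\Phi_A(x)=c_q\,E_{j_q+k}F_q(x),\qquad
c_q:=\prod_{p=q+1}^{s-1}\int_0^1F_p .
\]
The number $c_q$ does not depend on $k$, and \eqref{eq:mean} gives
\[
c_q\ge(1-1/s)^{s-1}>\tfrac13.
\]
Within the $q$th group, the address is fixed at $u_q$, so the first indicator
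in \eqref{eq:phi} equals $1$. The last sign is averaged out, even when $k=s$,
so the second indicator contributes $1/2$. Averaging over the last $s-k$
middle signs turns $Z_{q,s}$ into $Z_{q,k}$. Consequently
\[
E_{j_q+k}\Phi_A(x)
=c_q\Bigl(\frac12-\frac14Z^{(\varepsilon_q)}_{q,k}(x)\Bigr)
\qquad(0\le k\le s).
\]
Taking differences in $k$ and using \eqref{eq:eps}, we find
\[
\sum_{k=0}^{s-1}|\Delta_{j_q+k}\Phi_A(x)|
\ge\frac13\cdot\frac14\cdot\frac{\sqrt s}2=\frac{\sqrt s}{24}.
\]
Summation over the $s$ groups proves \eqref{eq:variation}.
\end{proof}

The next step places all the products $\Phi_A$ in one polynomial of
integral one.

\begin{proposition}\label{prop:block}
In the notation of Lemma~\ref{lem:products}, put $d:=8s^2$ and
\begin{equation}\label{eq:P}
P_s:=\prod_{j=0}^{\gamma-1}(1+r_jr_{\gamma+j})
\prod_{\nu=0}^{M-1}(1+\varphi_\nu r_{2\gamma+\nu}).
\end{equation}
This polynomial has the following properties.
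\begin{itemize}
\item[(i)] $0\le P_s\le2^d$.
\item[(ii)] $\int_0^1P_s=1$.
\item[(iii)] $\Spec(P_s)\subset[0,2^d)$.
\item[(iv)] For each $x\in[0,1)$ there is an integer $\ell(x)\in[1,2^d)$ with
\[
|S_{\ell(x)}(P_s;x)|\ge\frac{s^{3/2}}{96}.
\]
\end{itemize}
\end{proposition}

\begin{proof}
Since $h+1\le s$, we have $\gamma\le2s^2$ and $2\gamma+M\le d$. Each of the
$\gamma+M$ factors in \eqref{eq:P} lies in $[0,2]$, which gives (i).

For $A\subset\{0,\dots,M-1\}$ and $0\le v<2^\gamma$, let
\[
\mu(A,v):=2^\gamma v+\sum_{\nu\in A}2^{2\gamma+\nu}.
\]
These numbers run through the multiples of $2^\gamma$ in
$[0,2^{2\gamma+M})$, each occurring once. Expanding \eqref{eq:P}, with
$\Phi_\emptyset=1$, we obtain
\begin{equation}\label{eq:expansion}
P_s=\sum_A\sum_{v=0}^{2^\gamma-1}w_{\mu(A,v)}\,w_v\Phi_A .
\end{equation}
The spectrum of $w_v\Phi_A$ lies in $[0,2^\gamma)$, and
$w_{\mu(A,v)}w_k=w_{\mu(A,v)+k}$ for $0\le k<2^\gamma$. So the term indexed
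by $(A,v)$ has its spectrum in
\[
[\mu(A,v),\mu(A,v)+2^\gamma),
\]
and these intervals are pairwise disjoint. This proves (iii). It also proves
(ii), because the frequency $0$ occurs only in the term indexed by
$(\emptyset,0)$, which equals $1$.

The same observation, followed by \eqref{eq:Paley}, shows that for
$\mu=\mu(A,v)$,
\begin{equation}\label{eq:difference}
S_{\mu+v}(P_s)-S_\mu(P_s)=w_\mu S_v(w_v\Phi_A)
=w_\mu w_v\sum_{j=0}^{\gamma-1}v_j\Delta_j\Phi_A .
\end{equation}
Fix $x$ and take $A$ from Lemma~\ref{lem:products}. Either the positive or
the negative numbers among the $\Delta_j\Phi_A(x)$ contribute at least half
of the sum in \eqref{eq:variation}. Let $v_j=1$ at the corresponding
positions and $v_j=0$ elsewhere. Then $v\ge1$, so $1\le\mu<\mu+v<2^d$, and
\eqref{eq:difference} yields
\[
|S_{\mu+v}(P_s;x)-S_\mu(P_s;x)|\ge\frac{s^{3/2}}{48}.
\]
One of $\mu$ and $\mu+v$ can therefore serve as $\ell(x)$.
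\end{proof}

As in \cite{Goginava}, we pass from partial sums to means by making the gaps
in the spectrum longer than the window. We also keep track of $n/\lambda_n$.

\begin{corollary}\label{cor:means}
Assume \eqref{eq:lambda} and \eqref{eq:bad}. Let $s\ge2$ be a power of two,
and put $d:=8s^2$ and $T:=2^{d+1}$. There are a Walsh polynomial $W$, with
$0\le W\le T$ and $\int_0^1W=1$, and an integer $N$ such that for each
$x\in[0,1)$ some $n\in\{1,\dots,N\}$ satisfies
\[
\frac n{\lambda_n}\le T,\qquad
|V_n^{(\lambda)}(W;x)|\ge\frac{s^{3/2}}{96}.
\]
\end{corollary}

\begin{proof}
Let $N$ be the least positive integer with $N/\lambda_N>T$. Let $B$ be the
power of two with $\lambda_N<B\le2\lambda_N$. Then
$2^dB\le T\lambda_N<N$. Define
\[
W(x):=P_s(\{Bx\}),
\]
where the braces denote the fractional part. Since
$w_k(\{Bx\})=w_{Bk}(x)$, we have $W=\sum_k\widehat{P_s}(k)w_{Bk}$. By
Proposition~\ref{prop:block}, $0\le W\le T$ and $\int_0^1W=1$.

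Given $x$, put $\ell:=\ell(\{Bx\})$ and $n:=B\ell$. Then $n<N$. The
minimality of $N$ gives $n/\lambda_n\le T$, and the monotonicity of $\lambda$
gives $\lambda_n<B$. Every $k\in[n-\lambda_n,n]$ thus satisfies
$B(\ell-1)<k\le B\ell$, so that $S_k(W;x)=S_\ell(P_s;\{Bx\})$. Hence
\[
V_n^{(\lambda)}(W;x)=S_\ell(P_s;\{Bx\}),
\]
and Proposition~\ref{prop:block}(iv) applies.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Let $D_k:=\sum_{0\le j<k}w_j$ and $K_m:=\frac1m\sum_{k=1}^mD_k$ be the
Dirichlet and Fej\'er kernels, and let $*$ denote dyadic convolution. We use
two classical facts (see \cite{SWS}). First, $D_{2^j}\ge0$ and
$K_{2^j}\ge0$. Second, the operators $f\mapsto\sup_j|f*D_{2^j}|$ and
$f\mapsto\sup_m|f*K_m|$ are of weak type $(1,1)$; for the latter this is a
theorem of Schipp \cite{Schipp}. It follows that
\[
\mathcal Mf:=\sup_{j\ge0}\,|f|*(D_{2^j}+K_{2^j})
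\]
is of weak type $(1,1)$. We claim that
\begin{equation}\label{eq:domination}
|V_n^{(\lambda)}(f;x)|\le8\log_2\Bigl(\frac{2n}{\lambda_n}\Bigr)\mathcal Mf(x).
\end{equation}

Fix $n$ and put $p:=|\lambda_n|$. Write each $k\in[n-\lambda_n,n]$ as
$k=2^pq+t$ with $0\le t<2^p$. Then
\[
D_k=D_{2^pq}+w_{2^pq}D_t.
\]
By \eqref{eq:digits}, $D_v=w_v\sum_jv_jr_jD_{2^j}$, and therefore
$|D_{2^pq}|\le\sum_{j=p}^{|n|}D_{2^j}$.

To treat the second summand, let $G_t:=\sum_{k=0}^tD_k$, with $G_{-1}=G_0=0$.
If $t=2^j+t'$ and $0\le t'<2^j$, then
$G_t=2^jK_{2^j}+t'D_{2^j}+r_jG_{t'}$. Iterating, we get
\[
|G_t|\le\sum_{j=0}^{p-1}2^j(D_{2^j}+K_{2^j})\qquad(-1\le t<2^p).
\]
The window contains at most $2^{p+1}$ consecutive integers, so $q$ takes at
most three values. For each of them, the sum of the corresponding $D_t$ is a
difference of two of the functions $G_t$. Hence
\[
\Bigl|\frac1{\lambda_n+1}\sum_{k=n-\lambda_n}^nD_k\Bigr|
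\le\sum_{j=p}^{|n|}D_{2^j}+6\sum_{j=0}^{p-1}2^{j-p}(D_{2^j}+K_{2^j}),
\]
and so $|V_n^{(\lambda)}(f;x)|\le(|n|-p+7)\mathcal Mf(x)$. Both $|n|-p$ and
$1$ are at most $\log_2(2n/\lambda_n)$, which proves \eqref{eq:domination}.

Next, let $P$ be a Walsh polynomial with spectrum in $[0,m)$. If
$n-\lambda_n\ge m$, then $V_n^{(\lambda)}(P)=P$. Otherwise the window has
more than $n-m$ terms, of which at most $m$ differ from $P$. Thus
$V_n^{(\lambda)}(P)\to P$ uniformly. By \eqref{eq:domination},
\[
R(x):=\limsup_{n\to\infty}
\frac{|V_n^{(\lambda)}(f;x)-f(x)|}{\log_2(2n/\lambda_n)}
\le8\mathcal M(f-P)(x)+|f(x)-P(x)|.
\]
For every $\eta>0$, the set $\{R>\eta\}$ therefore has measure at most
$C\eta^{-1}\|f-P\|_1$. Walsh polynomials are dense in $L^1([0,1))$, so $R=0$
almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
We use the standard gliding hump argument, treating $\omega$ and $\psi$
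together as in \cite{Konyagin,Gabdullin}. Put $\Omega(t):=1+\omega(t)/t$.
Since $\omega(t)/t\ge\omega(1)>0$ for $t\ge1$, condition \eqref{eq:growth}
gives $\Omega(t)\psi(t)=o((\log t)^{3/4})$. Consequently, for
$T=2^{8s^2+1}$,
\begin{equation}\label{eq:room}
\frac{s^{3/2}}{\Omega(T)\psi(T)}\longrightarrow\infty\qquad(s\to\infty).
\end{equation}

We construct polynomials $W_a$, integers $N_a$ and weights $\delta_a$ by
induction, starting from $N_0:=1$. Suppose that they are known for the
indices less than $a$, and set
\[
C_a:=\sum_{k=1}^{a-1}\delta_k\sum_{j\ge0}|\widehat{W_k}(j)|<\infty .
\]
By \eqref{eq:room}, we can take a power of two $s_a\ge2$ so large that the
numbers
\[
T_a:=2^{8s_a^2+1},\qquad \delta_a:=\frac{2^{-a}}{N_{a-1}\Omega(T_a)}
\]
satisfy
\begin{equation}\label{eq:choice}
\frac{\delta_as_a^{3/2}}{96}\ge(a+C_a+1)\psi(T_a).
\end{equation}
Apply Corollary~\ref{cor:means} with $s=s_a$ to obtain $W$ and $N$. Put
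$W_a:=W$ and $N_a:=\max\{N,N_{a-1}\}$. This completes the induction step.

Define
\[
f:=\sum_{a=1}^\infty\delta_aW_a .
\]
The terms are nonnegative and $\sum_a\delta_a\le1$. The series therefore
converges almost everywhere and in $L^1([0,1))$, with $f\ge0$ and
$\|f\|_1\le1$. Since $\omega$ is convex and continuous and $\omega(0)=0$, we
have almost everywhere
\[
\omega(f)\le\sum_{a=1}^\infty\delta_a\,\omega(W_a)
\le\sum_{a=1}^\infty\delta_a\,\Omega(T_a)W_a
\le\sum_{a=1}^\infty2^{-a}W_a .
\]
The second inequality uses $0\le W_a\le T_a$ and the monotonicity of
$\omega(t)/t$. Integrating, we see that $f\in L_\omega([0,1))$.

Now fix $x\in[0,1)$ and $a\in\mathbb N$. Corollary~\ref{cor:means} provides
$n=n_a(x)\le N_a$ with
\begin{equation}\label{eq:main-term}
\frac n{\lambda_n}\le T_a,\qquad
|V_n^{(\lambda)}(\delta_aW_a;x)|\ge\frac{\delta_as_a^{3/2}}{96}.
\end{equation}
Every partial sum of $W_k$ is bounded by $\sum_j|\widehat{W_k}(j)|$, so the
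earlier terms satisfy
\[
\Bigl|V_n^{(\lambda)}\Bigl(\sum_{k<a}\delta_kW_k;x\Bigr)\Bigr|\le C_a.
\]
For the later terms we use the elementary bound
\begin{equation}\label{eq:trivial}
|V_n^{(\lambda)}(g;x)|\le n\|g\|_1,
\end{equation}
valid for every integrable $g$ at every point. Since
$\delta_k\le2^{-k}/N_a$ for $k>a$, it gives
\[
\Bigl|V_n^{(\lambda)}\Bigl(\sum_{k>a}\delta_kW_k;x\Bigr)\Bigr|
\le N_a\sum_{k>a}\delta_k\le1 .
\]
These two estimates, together with \eqref{eq:choice}, \eqref{eq:main-term}
and $\psi\ge1$, show that
\[
|V_n^{(\lambda)}(f;x)|\ge(a+C_a+1)\psi(T_a)-C_a-1
\ge a\,\psi(T_a)\ge a\,\psi(n/\lambda_n).
\]
Finally, this inequality and \eqref{eq:trivial} with $g=f$ force
$n_a(x)\ge a$. Letting $a\to\infty$ proves the assertion at the arbitrary
point $x$.
\end{proof}

\begin{remark}
The trigonometric analogue of \cite[Theorem 1.1(b)]{Goginava} was left open
in that paper. It follows by inserting Gabdullin's polynomials into the
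argument above. By \cite[Proposition 2.1]{Gabdullin}, there is an absolute
constant $c>0$ such that, for arbitrarily large $d$, some nonnegative
trigonometric polynomial $Q$ of mean value $1$ and degree less than $2^d$
satisfies
\[
\max_{0\le\ell<2^d}S_\ell(Q;x)\ge c\sqrt d\qquad\text{for every }x.
\]
Here $S_\ell$ is the symmetric trigonometric partial sum, and necessarily
$Q\le2^{d+1}$. In the proof of Corollary~\ref{cor:means}, take $W(x)=Q(Bx)$
and $n=B(\ell+1)-1$. The corollary then holds with $c\sqrt d$ in place of
$s^{3/2}/96$. For normalized measure, \eqref{eq:trivial} holds with $3n$ in
place of $n$, so we replace $N_a$ by $3N_a$ in the last proof. This gives the
trigonometric form of Theorem~\ref{thm:main}(b) with exponent $1/2$. Our
exponent $3/4$ depends on \eqref{eq:Paley}, and we do not claim it for the
trigonometric system.
\end{remark}

Under \eqref{eq:bad}, almost everywhere convergence of the Walsh means fails
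in $L(\log L)^\beta$ for $0\le\beta<3/4$ by Theorem~\ref{thm:main}. It holds
for $\beta>1$, since the partial sums then converge \cite{Sjolin-Soria}.

\begin{question}
Assume \eqref{eq:lambda} and \eqref{eq:bad}, and let $3/4\le\beta<1$. Do the
means $V_n^{(\lambda)}(f)$ converge almost everywhere for every
$f\in L(\log L)^\beta$?
\end{question}

\end{document}
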